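\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\usepackage[letterpaper]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\Wedge}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Img}{Im}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Td}{Td}
\numberwithin{equation}{section}

\begin{document}
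\title[Three-connected complex fourfolds]
{A complex structure on $\HP^2\#\HP^2\#(S^4\times S^4)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $\HP^2\#\HP^2\#(S^4\times S^4)$, the smallest
three-connected almost complex eight-manifold, admits a complex
structure. The fourfold is fibered over $\PP^1$ by complex three-tori and
has five singular fibers. A second fibration settles the next case. It
follows that every closed three-connected almost complex eight-manifold
with $b_4\leq15$ admits a complex structure.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{int}

Our aim is to produce compact complex fourfolds which are
three-connected. Yau asked whether every closed almost complex manifold
of real dimension at least six admits a complex structure
\cite[Problem~52]{Yau}, and the $(n-1)$-connected $2n$-manifolds are
natural test cases. For $n=3$ the smallest one is $S^6$, which was
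recently shown to be complex by Alp\"oge--Claude \cite{AC}; see also Engel
\cite{Engel}. For $n=4$, none of $S^8$, $\HP^2$ and $S^4\times S^4$ is
almost complex. M\"uller and Geiges \cite{MG} found that the connected sums
\begin{align}\label{Md}
 M_d=\#\,2d\,\HP^2\ \#\ (2d-1)(S^4\times S^4),\qquad d\geq1,
\end{align}
are almost complex. The first of these has the least $b_4$ among all
three-connected almost complex eight-manifolds, so it occupies the place
that $S^6$ has in dimension six. To our knowledge, no compact complex
fourfold with $b_1=b_2=b_3=0$ was previously known.

We build fourfolds $X_1$ and $X_2$ diffeomorphic to $M_1$ and $M_2$. Each
begins as a list of unipotent matrices $1+N\in SL_6(\ZZ)$, with $N^2=0$,
whose product is the identity. We realize the list as the monodromy of a
holomorphic family of unpolarized three-tori over a punctured sphere.
Each puncture is filled by a toric degeneration, whose type $r$ is the
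rank of $N$. A logarithmic transformation of multiplicity one along a
smooth fiber then kills the fundamental group.

The singular fibers are reduced and irreducible. They are listed in
\eqref{fibers}, where $\mathrm{dP}_6$ is the toric del Pezzo surface of
degree six. The last two columns give the number of fibers of each type.
\begin{align}\label{fibers}
\begin{array}{c|c|c|c|c}
 r&\text{normalization of the fiber}&\chi&X_1&X_2\\\hline
 1&\PP^1\text{-bundle over a two-torus}&0&0&4\\
 2&\mathrm{dP}_6\text{-bundle over an elliptic curve}&0&4&0\\
 3&\text{permutohedral toric threefold}&6&1&2
\end{array}
\end{align}

\begin{theorem}\label{main}
For $d=1,2$ there is a compact complex fourfold $X_d$ with the following
properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $X_d$ is diffeomorphic to $M_d$. In particular,
$\HP^2\#\HP^2\#(S^4\times S^4)$ admits a complex structure.
\item There is a holomorphic map $f:X_d\to\PP^1$ whose smooth fibers are
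complex three-tori and whose singular fibers are those in \eqref{fibers}.
\end{enumerate}
Moreover, every closed three-connected almost complex eight-manifold with
$b_4\leq15$ is diffeomorphic to $X_1$ or $X_2$, and so admits a complex
structure.
\end{theorem}

The numbers in \eqref{fibers} come from an Euler characteristic count. A
fiber of type $r$ lowers the rank of $R^1f_*\FF_p$ by $r$ and that of
$R^2f_*\FF_p$ by $r(5-r)$. For our two configurations these drops leave no
room for first cohomology on the base, once the invariants and
coinvariants of the monodromy are known. Since the count works for every
prime $p$, it also excludes torsion.

Toric fillings, a logarithmic transformation and the Leray spectral
sequence are the framework of the constructions on $S^6$ in
\cite{AC,Engel,Via}. The fillings go back to Mumford \cite{Mumford}; Yang
\cite{Yang} gives a local quotient theorem in any dimension. We include
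proofs of the local statements that we use.
Sections~\ref{per}--\ref{fill} construct a fourfold from a list of
matrices. Section~\ref{mon} gives the two lists, and Section~\ref{top}
identifies the resulting manifolds.

\subsection{Scope}
We do not decide whether $M_d$ is complex for $d\geq3$, and Yau's problem
remains open for three-connected eight-manifolds with $b_4\geq16$.
Remark~\ref{limit} shows that the fibers in \eqref{fibers} cannot reach
$d\geq4$.

\subsection{Other related work}
The period domain of complex tori contains twistor conics, which underlie
Blanchard's non-K\"ahler examples \cite{Blanchard}. Viaclovsky
\cite{Combs} attaches such conics to the period map of \cite{AC} and
smooths the resulting comb. We have no holomorphic period map to begin
with, so we use the conics to correct a smooth one. This is a linear form
of the Runge approximation with bubbles of Donaldson \cite{Donaldson} and
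Gournay \cite{Gournay}.

Our second list contains as a summand the monodromy of Matsumoto's torus
fibration of $S^4$ \cite{Matsumoto}. Two opposite nodal fibers and a
twisted gluing also appear in the complex structure on $T^2\times S^4$ of
Gao--Tang--Yan \cite{GTY}. For almost complex manifolds with few nonzero
Betti numbers, see Albanese--Milivojevi\'c \cite{AM} and Su \cite{Su}.

\section{The period family}\label{per}

Let $L=\ZZ^6$ and $V=\Hom(L,\ZZ)$. These will be the first homology and
cohomology of a smooth fiber. We say that $T=1+N\in SL(L)$ has
\emph{type} $r\in\{1,2,3\}$ if $N^2=0$ and $NL$ is a direct summand of rank
$r$. There is then an \emph{adapted basis} $a_1,b_1,a_2,b_2,a_3,b_3$ of $L$
in which
\begin{align}\label{adapted}
 Nb_k=a_k\qquad(1\leq k\leq r)
\end{align}
and $N$ kills the other basis vectors. If $r=3$, a change of the $b_k$
induces the same change of the $a_k$, so all adapted bases give the same
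orientation. If $r<3$, either orientation can be obtained by changing the
sign of $b_3$.

A \emph{monodromy list} is a sequence $T_1,\ldots,T_n$ of such elements,
of types $r_1,\ldots,r_n$, such that $T_1\cdots T_n=1$ and the elements of
type three all give the same orientation. Fix a monodromy list, and fix
adapted bases for all the $T_j$ with a common orientation.

Choose distinct points $p_1,\ldots,p_n\in\PP^1$ with complement $U$. The
list makes $L$ and $V$ into local systems on $U$. Near $p_j$ take a
coordinate $t$ centered at $p_j$, write $r=r_j$, and put
\begin{align*}
 \ell(t)=\frac{\log t}{2\pi i},\qquad
 E_r=\begin{pmatrix}I_r&0\\0&0\end{pmatrix}\in M_3(\ZZ).
\end{align*}
Let $\alpha_k,\beta_k$ be dual to $a_k,b_k$. Continuation around $p_j$
replaces $\alpha_k$ by $\alpha_k-\beta_k$ for $k\leq r$. Hence
\begin{align}\label{frame}
 \alpha_k+\ell\beta_k\quad(k\leq r),\qquad
 \alpha_k\quad(k>r),\qquad \beta_1,\beta_2,\beta_3
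\end{align}
is a single-valued frame of $V\otimes\cO_U$. These frames extend
$V\otimes\cO_U$ to a holomorphic vector bundle $\cV$ on $\PP^1$.

The period domain $\cD$ is the set of complex three-planes
$P\subset V_\CC$ with $P\cap\overline P=0$. It is the space of complex
structures on $L_\RR$. It has two components, one for each orientation,
and each is homotopy equivalent to $SO(6)/U(3)=\CC\PP^3$. For a matrix
$Z\in M_3(\CC)$, let $P_Z$ be the span of the vectors
$\alpha_k+\sum_lZ_{kl}\beta_l$. If the symmetric part of $\Img Z$ is
positive definite, then $P_Z$ lies in $\cD$ and induces the orientation of
the adapted basis.

Consider linear maps $s,a:\CC^3\to V_\CC$ with $a$ of rank two, and choose
a basis $v_1,v_2,v_3$ of $\CC^3$ with $av_3=0$. Call the pair $(s,a)$
\emph{admissible} if, for every $[z_0:z_1]\in\PP^1$, the vectors
\begin{align}\label{conic}
 z_0sv_1+z_1av_1,\qquad z_0sv_2+z_1av_2,\qquad sv_3
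\end{align}
span a three-plane in $\cD$. This does not depend on the basis. At $[1:z]$
the plane is the image of $s+za$.

\begin{lemma}\label{adm}
Admissibility is an open condition on pairs $(s,a)$ with $a$ of rank two.
If the image of $s$ belongs to $\cD$, then the maps $a$ for which $(s,a)$
is admissible span $\Hom(\CC^3,V_\CC)$.
\end{lemma}

\begin{proof}
Openness follows from compactness of $\PP^1$. Given $s$, take any basis
$v_k$, put $u_k=sv_k$, and define $av_1=\bar u_2$, $av_2=-\bar u_1$,
$av_3=0$. In the basis $u_k,\bar u_k$, the three vectors \eqref{conic} and
their conjugates have determinant $\pm(|z_0|^2+|z_1|^2)^2$. Thus $(s,a)$ is
admissible; the corresponding curve is a twistor conic. The admissible
$a$ therefore form a nonempty open subset of the connected complex
manifold of rank-two maps. A linear functional which vanishes on them
vanishes on all rank-two maps, and so is zero.
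\end{proof}

\begin{proposition}\label{runge}
There is a holomorphic subbundle $\cF\subset\cV$ of rank three whose
fibers over $U$ belong to $\cD$. It can be chosen so that near each $p_j$
its fiber is $P_{Z(t)}$, with
\begin{align}\label{Z}
 Z(t)=\ell(t)E_{r}+Z_0(t),\qquad \|Z_0(t)-iI\|\leq\tfrac12,
\end{align}
where $Z_0$ is holomorphic at $t=0$ and the norm is the operator norm.
\end{proposition}

\begin{proof}
Near each puncture take the planes $P_Z$ with $Z=\ell E_r+iI$. They are
constant in the frame \eqref{frame}, and they all lie in one component of
$\cD$. This component is simply connected and preserved by the monodromy.
Hence the planes extend to a smooth subbundle $\cE\subset\cV$ whose fibers
over $U$ lie in $\cD$. Project the $\bar\partial$-operator of $\cV$
orthogonally onto $\cE$. This makes $\cE$ a holomorphic bundle, and the
inclusion is a smooth section $s$ of $H=\Hom(\cE,\cV)$ which is
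holomorphic near the punctures. We will replace $s$ by a meromorphic
section whose residues are admissible.

\smallskip
\noindent\emph{The residue directions.}
Call a holomorphic section $a$ of $H$ near a closed coordinate disc in $U$
\emph{good} if $(s,a)$ is admissible at each point of the disc. By
Lemma~\ref{adm}, every point of $U$ lies in a disc on which $H$ has a frame
of good sections: take them constant in local trivializations of $\cE$ and
$V$. A partition of unity gives a finite sum
\begin{align*}
 \bar\partial s=\sum_\nu\chi_\nu a_\nu\,d\bar t_\nu,
\end{align*}
where $a_\nu$ is good on a disc $D_\nu\Subset U$ with coordinate $t_\nu$,
and $\chi_\nu\in C_c^\infty(D_\nu)$.

Choose one more disc $D_0\Subset U$ with a good frame, disjoint from all
the $\overline{D_\nu}$. The space $H^0(K_{\PP^1}\otimes H^*)$ is finite
dimensional, and each of its nonzero elements pairs with some member of
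the frame to give a nonzero holomorphic form on $D_0$. We can therefore
choose finitely many distinct points $x_l\in D_0$, and members $a'_l$ of
the frame, so that no nonzero element annihilates every $a'_l(x_l)$. Let
$H'\supset H$ be the vector bundle whose sections may have a simple pole
at $x_l$ with residue in $\CC a'_l(x_l)$. Serre duality gives $H^1(H')=0$.
By elliptic estimates, $\bar\partial$ on $H'$ has a right inverse which is
bounded for the supremum norms. All these choices are now fixed.

\smallskip
\noindent\emph{An approximate solution.}
Divide each $D_\nu$ into squares of side $\epsilon$. In each square $Q$
which meets the support of $\chi_\nu$, choose a point $t_Q$. Counting all
$\nu$ together, only boundedly many squares lie within distance $\epsilon$
of a given one. Choosing the points one at a time, we can thus keep them
$c\epsilon$ apart in a fixed metric, with $c>0$ independent of $\epsilon$.
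On $D_\nu$ set
\begin{align*}
 w_\nu(t)=\frac1\pi\sum_Q\int_Q\chi_\nu(\zeta)
 \left(\frac1{t-t_Q}-\frac1{t-\zeta}\right)dA(\zeta).
\end{align*}
This function has at most simple poles at the $t_Q$, and elsewhere
$\bar\partial w_\nu=-\chi_\nu\,d\bar t_\nu$.

For a square at distance at least $2\epsilon$ from $t$, the expression in
parentheses is at most $C\epsilon|t-\zeta|^{-2}$ in absolute value. These
squares contribute $O(\epsilon|\log\epsilon|)$ in total. There are
boundedly many other squares. For each of them the second term contributes
$O(\epsilon)$, and so does the first, unless $t$ is within $c\epsilon/3$ of
$t_Q$. This exception occurs for at most one pair $(\nu,Q)$.

Fix $\rho_\nu\in C_c^\infty(D_\nu)$ equal to one near the support of
$\chi_\nu$, and put $s_1=s+\sum_\nu\rho_\nu w_\nu a_\nu$. Away from the
poles,
\begin{align*}
 \bar\partial s_1=\sum_\nu w_\nu a_\nu\,\bar\partial\rho_\nu .
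\end{align*}
The right side is smooth and tends uniformly to zero with $\epsilon$.

\smallskip
\noindent\emph{The exact solution.}
Write the right side as $\bar\partial h$, with $h$ a uniformly small
section of $H'$. Then $s_2=s_1-h$ is a meromorphic section of $H$. By the
estimates above, at each point other than a pole we have either
$s_2=s+o(1)$ or
\begin{align}\label{onepole}
 s_2=\bigl(s+o(1)\bigr)+za .
\end{align}
Here $z\in\CC$, the section $a$ is a single one of the $a_\nu$ or $a'_l$,
good at that point, and $o(1)$ is uniform as $\epsilon\to0$. The first
alternative holds on fixed discs $\Delta_j$ about the punctures.

Let $\cF$ be the subbundle which agrees with the image of $s_2$ at a
general point. Outside the discs $\Delta_j$, openness of admissibility and
\eqref{onepole} show that, for small $\epsilon$, these images remain in a
compact subset of the bundle of period domains. Their limits at the poles
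therefore lie in $\cD$ as well. On $\Delta_j$ the bundle $\cF$ is uniformly
close to $\cE$ in the frame \eqref{frame}, which gives \eqref{Z}. For
$0<|t|<1$ the symmetric part of $\Img Z$ is then positive definite, so
these fibers also lie in $\cD$.
\end{proof}

Evaluation embeds $L$ as a lattice in each fiber of $\cF^*|_U$. The
quotient
\begin{align}\label{XU}
 X_U=(\cF^*|_U)/L\longrightarrow U
\end{align}
is a holomorphic family of compact three-tori. It has a zero section, and
its monodromy on first homology is given by the list.

\section{The local completions}\label{fill}

We first work at one puncture, with monodromy $T=1+N$ of type $r$, on a
disc $\Delta=\{|t|<\delta\}$ where \eqref{Z} holds and $\delta\leq1/2$.
Over $\Delta^*$, exponentiation presents $X_U$ as the quotient of
$(\CC^*)^3\times\Delta^*$ by
\begin{align}\label{deck}
 g_m(z,t)=\bigl(\exp(2\pi iZ(t)m)\cdot z,\ t\bigr),\qquad m\in\ZZ^3 .
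\end{align}

\subsection{The toric fillings}

The hyperplanes $\xi_k\in\ZZ$ and $\xi_k-\xi_l\in\ZZ$ cut $\RR^r$ into
unimodular simplices, with $r!$ of them in each unit cube. The cones over
these simplices at height one define a toric manifold $Y_r$ of dimension
$r+1$. A simplex with vertices $v_0,\ldots,v_r$ gives a chart with
coordinates $w_0,\ldots,w_r$, in which
\begin{align}\label{chart}
 t=w_0\cdots w_r,\qquad z_k=\prod_lw_l^{(v_l)_k}\quad(k\leq r).
\end{align}
Let $\widetilde X$ be the part of $Y_r\times(\CC^*)^{3-r}$ over $\Delta$.
Each $g_m$ extends to $\widetilde X$. Indeed, it is the toric automorphism
which translates the triangulation by $(m_1,\ldots,m_r)$, followed by the
action of $\exp(2\pi iZ_0(t)m)\in(\CC^*)^3$.

\begin{proposition}\label{mum}
The quotient $X_\Delta=\widetilde X/\ZZ^3$ is a complex manifold, proper
over $\Delta$, and the zero section extends to it. Its central fiber $W$
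is a reduced irreducible divisor with normal crossings. The normalization
and Euler characteristic of $W$ are given in \eqref{fibers}.
\end{proposition}

\begin{proof}
For $t\neq0$ define
\begin{align*}
 y=-\frac1{2\pi}(\Img Z(t))^{-1}(\log|z_1|,\log|z_2|,\log|z_3|)\in\RR^3 .
\end{align*}
Then $y\circ g_m=y+m$. By \eqref{Z}, the matrix $\Img Z$ is within $1/2$
of the diagonal matrix $I+(\Img\ell)E_r\geq I$. Consequently $y$ is bounded
on a set exactly when the functions
\begin{align*}
 \xi_k=\frac{\log|z_k|}{\log|t|}\quad(k\leq r),\qquad
 \log|z_k|\quad(k>r)
\end{align*}
are bounded there. In the chart \eqref{chart}, the barycentric coordinates
of $\xi$ are $\log|w_l|/\log|t|$. They sum to one, and they are bounded
below where the $w_l$ are bounded. So $y$ is bounded on relatively compact
sets. Conversely, $\xi$ lies in the simplex exactly when all
$|w_l|\leq1$. So over a compact subdisc, any set on which $y$ is bounded is
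relatively compact.

If a relatively compact open set meets its translate by $g_m$, it does so
at a point with $t\neq0$, and this bounds $m$. Thus the action is properly
discontinuous. It is free because $\ZZ^3$ has no torsion. Over a closed
subdisc, the closure of $\{y\in[0,1]^3\}$ is compact and has dense image in
the quotient. This proves properness.

The zero section is $z=(1,1,1)$. It extends in the open set
$(\CC^*)^3\times\Delta$ belonging to the vertex $0$. The components of
$\{t=0\}\subset\widetilde X$ correspond to the vertices and are permuted
transitively, with stabilizer $0\times\ZZ^{3-r}$. Hence the normalization
of $W$ is a bundle over a complex torus of dimension $3-r$. Its fiber is
the toric variety of the star of a vertex, namely the permutohedral
variety of dimension $r$.

Finally, $W$ has one stratum for each simplex modulo translation. The
stratum of a $k$-simplex is a quotient of $(\CC^*)^{3-k}$ by a discrete
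subgroup, and has Euler characteristic zero unless $k=3$. There are six
point strata when $r=3$ and none otherwise.
\end{proof}

\subsection{Specialization in low degrees}

From now on we fix a prime $p$. Cohomology has coefficients in $\FF_p$,
and invariants and coinvariants of lattices are taken after reduction
modulo $p$. We need the following description of invariant bivectors.

\begin{lemma}\label{bivec}
Let $N$ be an endomorphism of rank $r$ of an $m$-dimensional vector space
over any field, with $N^2=0$. Let $b_1,\ldots,b_r$ span a complement of
$\ker N$, and put $a_k=Nb_k$. A bivector is fixed by $1+N$ if and only if
it is killed by $N$ acting as a derivation. The fixed bivectors are spanned
by
\begin{align}\label{fixed}
 \Wedge^2\ker N,\qquad a_k\wedge b_k,\qquad a_k\wedge b_l+a_l\wedge b_k ,
\end{align}
and form a subspace of codimension $r(m-1-r)$.
\end{lemma}

\begin{proof}
Write a bivector as
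$\beta=\beta_0+\sum_lx_l\wedge b_l+\sum_{k<l}c_{kl}b_k\wedge b_l$, with
$\beta_0\in\Wedge^2\ker N$ and $x_l\in\ker N$. Modulo $\Wedge^2\ker N$,
both $\Wedge^2(1+N)\beta-\beta$ and the derivation applied to $\beta$ equal
$\sum_{k<l}c_{kl}(a_k\wedge b_l-a_l\wedge b_k)$. So either condition forces
$c_{kl}=0$. Both expressions are then $\sum_lx_l\wedge a_l$. This vanishes
exactly when $x_l=\sum_ks_{kl}a_k$ with $s_{kl}=s_{lk}$. The codimension is
$\binom m2-\binom{m-r}2-\binom{r+1}2=r(m-1-r)$.
\end{proof}

\begin{proposition}\label{spec}
Let $F\subset X_\Delta$ be a smooth fiber. The restriction map
\begin{align}
 H^q(X_\Delta)\longrightarrow H^q(F)^T=(\Wedge^qV)^T
\end{align}
is bijective for $q\leq2$ and injective for $q=3$.
\end{proposition}

\begin{proof}
Let $W^\circ$ be the smooth locus of $W$. Put $X^*=X_\Delta\setminus W$ and
$X^\circ=X^*\cup W^\circ$. The complement of $X^\circ$ has complex
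codimension two, so $H^q(X_\Delta)\to H^q(X^\circ)$ is bijective for
$q\leq2$ and injective for $q=3$. We compare the Gysin and Wang sequences
\begin{gather*}
 H^{q-1}(X^*)\xrightarrow{\res}H^{q-2}(W^\circ)\longrightarrow
 H^q(X^\circ)\longrightarrow H^q(X^*)\xrightarrow{\res}H^{q-1}(W^\circ),\\
 0\longrightarrow(\Wedge^{q-1}V)_T\xrightarrow{\ w\ }H^q(X^*)
 \longrightarrow(\Wedge^qV)^T\longrightarrow0 .
\end{gather*}

The periods in $\ker N$ are holomorphic at $t=0$, and $W^\circ$ is the
quotient of $\CC^3$ by their values there. Let $K$ be the compact torus
$\ker N\otimes\RR/\ZZ$. The real span of these periods gives a map
$K\times\Delta\to X^\circ$ over $\Delta$, which at $t=0$ is a homotopy
equivalence $K\to W^\circ$. Pulling back both sequences by this map
identifies $\res\circ\,w$, up to sign, with restriction
\begin{align}\label{resw}
 (\Wedge^{q-1}V)_T\longrightarrow\Wedge^{q-1}(\ker N)^* .
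\end{align}
This is onto for every $q$. Hence $H^q(X^\circ)$ injects into $H^q(X^*)$,
with image the kernel of $\res$. For $q=1,2$ the map \eqref{resw} is
bijective, so this kernel maps isomorphically onto $(\Wedge^qV)^T$.

Now let $c\in H^3(X_\Delta)$ vanish on $F$. Then $c|_{X^*}=w(\omega)$, where
$\omega\in(\Wedge^2V)_T$ is a linear functional on $(\Wedge^2L)^T$. It
suffices to show that $\omega=0$. Since $c$ has no residue, $\omega$
vanishes on $\Wedge^2\ker N$. By Lemma~\ref{bivec}, it remains to show that
$\omega(Nb\wedge b)=0$ when $b$ is $b_k$ or $b_k+b_l$, with $k\neq l$ and
$k,l\leq r$.

Let $m\in\ZZ^3$ be the coefficient vector of such a $b$. It is an edge of
the triangulation. Therefore
$(\zeta,t)\mapsto(\zeta^{m_1},\zeta^{m_2},\zeta^{m_3},t)$ extends to a toric
map $\iota:Y_1|_\Delta\to\widetilde X$. Let $S$ be the quotient of $Y_1$
over a closed subdisc by $(\zeta,t)\mapsto(t\zeta,t)$. This is the Tate
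family, a compact oriented four-manifold whose boundary is a torus bundle
over a circle. Choose a continuous real function $h$ on the covering which
increases by one under the generator. The map
\begin{align*}
 \phi=\exp(2\pi i\,hZ_0(t)m)\cdot\iota
\end{align*}
intertwines that generator with $g_m$. It descends to a map
$S\to X_\Delta$ over the disc, which takes the class of a smooth fiber to
$\pm Nb\wedge b$. By naturality of the Wang sequence,
\begin{align*}
 \omega(Nb\wedge b)=\pm\langle\phi^*c,[\partial S]\rangle=0 .
\end{align*}
Thus $\omega=0$, and so $c=0$.
\end{proof}

\subsection{The logarithmic transformation}

Glue the fillings to $X_U$ at all the punctures. Choose a regular value
$p_0$, a small disc $\Delta_0$ centered at $p_0$, and a vector $e\in L$. On
$\Delta_0$ we regard $e$ as a holomorphic section of $\cF^*$. The
multivalued section $\ell(t)e$ is single-valued modulo the lattice, so
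translation by it is an automorphism of the family over $\Delta_0^*$. Use
this automorphism to reglue the family over $\Delta_0$ to the family over
$\PP^1\setminus\{p_0\}$. The result is a compact connected complex fourfold
with a holomorphic map
\begin{align}\label{global}
 f:X\longrightarrow\PP^1 .
\end{align}
The regluing changes neither the fibers nor the monodromy.

\section{The integral monodromy}\label{mon}

Let $e_1,\ldots,e_6$ be a basis of $L$, with dual basis $e^1,\ldots,e^6$.
The symbol $v\otimes\phi$ denotes the endomorphism $x\mapsto\phi(x)v$. We
abbreviate $e_k\wedge e_l$ to $e_{kl}$, and $e^k\wedge e^l$ to $e^{kl}$. If
$v_1,\ldots,v_r$ are part of a basis of $L$, if $\phi_1,\ldots,\phi_r$ are
part of a basis of $V$, and if all $\phi_k(v_l)=0$, then
$1+\sum v_k\otimes\phi_k$ has type $r$. Each matrix $T_j=1+N_j$ below is
written in this form.

\subsection{The two lists}

The list for $X_1$ is
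\begin{align}\label{list1}
\begin{split}
 N_1&=e_5\otimes(e^3-e^6)-e_2\otimes(e^1+e^6),\\
 N_2&=(e_1-e_5)\otimes e^3+e_2\otimes(e^1+e^3+e^5),\\
 N_3&=(e_4+e_5)\otimes(e^6-e^2)+e_3\otimes(e^5-e^1-e^4),\\
 N_4&=(e_4+e_5-e_1)\otimes e^2+e_3\otimes(e^1-e^2+e^4),\\
 N_5&=-(e_1+e_2+e_3)\otimes e^5+e_1\otimes(e^2-e^3)-e_4\otimes e^6 .
\end{split}
\end{align}
The list for $X_2$ is
\begin{align}\label{list2}
\begin{split}
 N_1&=e_2\otimes e^4+e_1\otimes e^3+e_5\otimes e^6,\\
 N_2&=e_3\otimes e^4+e_1\otimes e^2-e_5\otimes e^6,\\
 N_3&=-e_1\otimes(e^2+e^3),\\
 N_4&=-(e_1+e_2+e_3)\otimes e^4,\\
 N_5&=-N_6=e_4\otimes e^1 .
\end{split}
\end{align}
Put $A=\ZZ\langle e_1,\ldots,e_5\rangle$.

\begin{proposition}\label{mat}
These are monodromy lists, of types $(2,2,2,2,3)$ and $(3,3,1,1,1,1)$. In
both cases
\begin{align}\label{van}
 \sum_jN_jL=A .
\end{align}
\end{proposition}

\begin{proof}
The types and \eqref{van} can be read from the displayed vectors and
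covectors. For \eqref{list1}, multiplication gives
\begin{align}\label{RS}
 T_1T_2|_A=1+e_1\otimes e^3+e_2\otimes e^5,\qquad
 T_3T_4|_A=1-e_1\otimes e^2+e_3\otimes e^5 .
\end{align}
Their product is $1+(e_1+e_2+e_3)\otimes e^5+e_1\otimes(e^3-e^2)$. Applying
$T_4,T_3,T_2,T_1$ in turn to $e_6$ gives
\begin{align*}
 e_6,\qquad e_6+e_4+e_5,\qquad e_6+e_4+e_5+e_2,\qquad e_6+e_4 .
\end{align*}
Hence $T_1T_2T_3T_4=1-N_5=T_5^{-1}$. There is only one element of type
three, so the orientation condition is empty.

For \eqref{list2} we have $T_5T_6=1$ and
\begin{align*}
 T_1T_2=1+(e_1+e_2+e_3)\otimes e^4+e_1\otimes(e^2+e^3)=T_4^{-1}T_3^{-1}.
\end{align*}
Adapted bases for $T_1$ and $T_2$ are $(e_2,e_4,e_1,e_3,e_5,e_6)$ and
$(e_3,e_4,e_1,e_2,-e_5,e_6)$. Both have determinant $-1$.
\end{proof}

\subsection{Invariants and coinvariants}

Let $\Gamma$ be the group generated by the $T_j$.

\begin{lemma}\label{inv}
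Modulo every prime, $(\Wedge^3V)^\Gamma=0$ for both lists. In degrees one
and two the invariants and coinvariants are
\begin{align}\label{ivtab}
\begin{array}{c|c|c|c|c}
 &V^\Gamma&V_\Gamma&(\Wedge^2V)^\Gamma&(\Wedge^2V)_\Gamma\\\hline
 X_1&\FF_pe^6&0&0&0\\
 X_2&\FF_pe^6&\FF_p[e^5]&\FF_pe^{56}&\FF_p[e^{56}].
\end{array}
\end{align}
\end{lemma}

\begin{proof}
Equation~\eqref{van} gives $V^\Gamma=\FF_pe^6$ in both cases. We use
throughout that the coinvariants of a representation are dual to the
invariants of its dual.

\smallskip
\noindent\emph{The first list.}
The covectors in $N_5,N_2,N_4$ span $V$. Hence $L$ and $A$ have no
invariants, and $V_\Gamma=0$. The subspaces $N_jA$ with $j\leq4$ span $A$,
so $A^*$ has no invariants.

Apply \eqref{fixed} to the two elements in \eqref{RS}. Their fixed
bivectors in $\Wedge^2A$ are spanned respectively by
\begin{align*}
 &e_{12},\ e_{13},\ e_{14},\ e_{15}+e_{23},\ e_{24},\ e_{25},\\
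 &e_{12},\ e_{13},\ e_{14},\ e_{15}+e_{23},\ e_{34},\ e_{35}.
\end{align*}
So an invariant lies in the span of the first four. The derivation $N_1$
kills $e_{12}$ and $e_{15}+e_{23}$, and it sends $e_{13}$ and $e_{14}$ to
$e_{15}-e_{23}$ and $-e_{24}$. The derivation $N_3$ acts on the two
remaining bivectors by
\begin{align*}
 e_{12}\longmapsto e_{23}-e_{14}-e_{15},\qquad
 e_{15}+e_{23}\longmapsto e_{13}+e_{34}.
\end{align*}
Both pairs of images are independent in every characteristic. By
Lemma~\ref{bivec}, $\Wedge^2A$ has no invariants.

The same calculation applies to the transposes. The elements of
$\Wedge^2A^*$ fixed by the two matrices in \eqref{RS} are spanned
respectively by
\begin{align*}
 &e^{25},\ e^{35},\ e^{45},\ e^{15}+e^{23},\ e^{13},\ e^{34},\\
 &e^{25},\ e^{35},\ e^{45},\ e^{15}+e^{23},\ e^{12},\ e^{24}.
\end{align*}
The transpose of $N_1|_A$ kills $e^{35}$ and $e^{15}+e^{23}$, and sends
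$e^{25}$ and $e^{45}$ to $e^{23}-e^{15}$ and $-e^{34}$. The transpose of
$N_3|_A$ gives
\begin{align*}
 e^{35}\longmapsto e^{23}-e^{15}-e^{45},\qquad
 e^{15}+e^{23}\longmapsto e^{25}-e^{24}.
\end{align*}
Thus $\Wedge^2A^*$ has no invariants either.

Since $\Gamma$ acts trivially on $L/A$ and on $\Wedge^5A$, there are exact
sequences
\begin{gather*}
 0\to\Wedge^2A\to\Wedge^2L\to A\to0,\qquad
 0\to A^*\to\Wedge^2V\to\Wedge^2A^*\to0,\\
 0\to\Wedge^2A^*\to\Wedge^3V\to\Wedge^2A\to0 .
\end{gather*}
The outer terms have no invariants, so neither do the middle terms.

\smallskip
\noindent\emph{The second list.}
Here $L=B\oplus C$ as a representation, with
$B=\ZZ\langle e_1,\ldots,e_4\rangle$ and $C=\ZZ\langle e_5,e_6\rangle$. The
restrictions of $N_1,N_2,N_5$ to $B$ have images spanning $B$ and no common
kernel. Thus $B$ and $B^*$ have no invariants. By \eqref{fixed}, the
bivectors of $B$ fixed by $T_1$ and by $T_2$ are spanned respectively by
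\begin{align*}
 e_{12},\ e_{13},\ e_{24},\ e_{14}+e_{23}
 \qquad\text{and}\qquad
 e_{12},\ e_{13},\ e_{34},\ e_{14}-e_{23}.
\end{align*}
So an invariant lies in the span of $e_{12}$, $e_{13}$ and $e_{14}+e_{23}$.
The derivation $N_3$ kills the first two and sends the third to
$e_{12}-e_{13}$. The derivation $N_5$ sends the first two to $-e_{24}$ and
$-e_{34}$. Hence $\Wedge^2B\simeq\Wedge^2B^*$ has no invariants.

As $\Wedge^3B^*\simeq B$, the representations $\Wedge^kB^*$ with
$1\leq k\leq3$ have neither invariants nor coinvariants. The same is true
of $\Wedge^kB^*\otimes\Wedge^lC^*$, because $\Wedge^lC^*$ has a filtration
with trivial quotients. For $q\leq3$, only the summand $\Wedge^qC^*$ of
$\Wedge^qV$ can therefore contribute. This gives the second row of
\eqref{ivtab} and the vanishing in degree three.
\end{proof}

\section{Identification with \texorpdfstring{$M_1$ and $M_2$}{M1 and M2}}
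\label{top}

Let $X_1$ and $X_2$ be the fourfolds \eqref{global} obtained from
\eqref{list1} and \eqref{list2}, with $e=e_6$ in the logarithmic
transformation. By Propositions~\ref{mum} and~\ref{mat}, their singular
fibers are those in \eqref{fibers}, and
\begin{align}\label{euler}
 \chi(X_d)=6d .
\end{align}

\subsection{The fundamental group}

\begin{proposition}\label{pi}
The fourfolds $X_1$ and $X_2$ are simply connected.
\end{proposition}

\begin{proof}
The open set $f^{-1}(U\setminus\{p_0\})$ is the complement of a divisor,
so its fundamental group surjects onto $\pi_1(X_d)$. That group is
generated by $L$ and by the loops in the zero section. The zero section
extends over the simply connected set $\PP^1\setminus\{p_0\}$, so these
loops die in $X_d$. Since they act on $L$ by the monodromy, $\pi_1(X_d)$ is
a quotient of $L/\sum N_jL$. By \eqref{van} it is generated by $e_6$.

Over a small circle about $p_0$ we have two sections. One extends over the
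outside of the circle and the other over the inside, so both are
null-homotopic in $X_d$. They differ by translation by $\ell(t)e_6$, which
traverses the loop $e_6$ once. Hence $e_6$ is trivial.
\end{proof}

\subsection{The Leray page}

\begin{proposition}\label{conn}
The fourfolds $X_1$ and $X_2$ are three-connected.
\end{proposition}

\begin{proof}
By Proposition~\ref{pi}, the universal coefficient theorem and the
Hurewicz theorem, it is enough to prove that
$H^2(X_d,\FF_p)=H^3(X_d,\FF_p)=0$ for every prime $p$.

Put $\cH^q=R^qf_*\FF_p$. Proposition~\ref{spec} holds on all small discs
about a puncture. It shows that $\cH^q$ is the direct image from $U$ of the
local system $\Wedge^qV$ for $q\leq2$, and a subsheaf of that direct image
for $q=3$. In particular $H^0(\cH^3)=0$ by Lemma~\ref{inv}. For $q\leq2$,
\begin{align*}
 H^0(\PP^1,\cH^q)=(\Wedge^qV)^\Gamma,\qquad
 H^2(\PP^1,\cH^q)=H^2_c(U,\Wedge^qV)=(\Wedge^qV)_\Gamma .
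\end{align*}
The Euler characteristic of $\cH^q$ is twice its generic rank minus the
sum of the drops in stalk dimension. With Lemma~\ref{bivec} this gives
\begin{align}\label{count}
 \chi(\cH^1)=12-\sum_jr_j,\qquad \chi(\cH^2)=30-\sum_jr_j(5-r_j).
\end{align}
These numbers are $(1,0)$ for $X_1$ and $(2,2)$ for $X_2$. In each case
they equal $\dim H^0+\dim H^2$, by \eqref{ivtab}. Consequently
\begin{align*}
 H^1(\PP^1,\cH^1)=H^1(\PP^1,\cH^2)=0 .
\end{align*}
The dimensions of the terms $E_2^{k,q}$ with $q\leq2$ are therefore
\begin{align}\label{page}
 X_1:\quad
\begin{array}{c|ccc}
 q=2&0&0&0\\ q=1&1&0&0\\ q=0&1&0&1\\\hline k&0&1&2
\end{array}
\qquad\qquad
 X_2:\quad
\begin{array}{c|ccc}
 q=2&1&0&1\\ q=1&1&0&1\\ q=0&1&0&1\\\hline k&0&1&2
\end{array}
\end{align}
and $E_2^{0,3}=0$.

Since $H^1(X_d)=0$, the class $\eta=d_2(e^6)$ is nonzero and generates
$E_2^{2,0}$. For $X_1$ nothing is then left in total degrees two and three.

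For $X_2$ we must also show that $d_2:E_2^{0,2}\to E_2^{2,1}$ is nonzero.
We use the multiplicative argument of \cite{Engel}; see also
\cite[Section~5]{Via}. The product $e^6\cdot e^{56}$ lies in
$E_2^{0,3}=0$, so the Leibniz rule gives
\begin{align*}
 e^6\cdot d_2(e^{56})=\eta\cdot e^{56}\quad\text{in }E_2^{2,2}.
\end{align*}
The right side is a nonzero multiple of $[e^{56}]\neq0$. Thus
$d_2(e^{56})\neq0$, and again nothing survives in total degrees two and
three.
\end{proof}

\subsection{The diffeomorphism type}

We use three known results.
\begin{enumerate}[label=\textup{(\alph*)}]
\item A closed oriented three-connected smooth eight-manifold is
determined, up to connected sum with a homotopy sphere, by its
intersection form together with the class $p_1/2$ \cite{Wall}.
\item If a unimodular lattice has rank at least four more than the
absolute value of its signature, then any two primitive characteristic
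vectors of the same square differ by an isometry \cite{WallO}.
\item For every homotopy eight-sphere $\Sigma$, the manifold
$\HP^2\#\Sigma$ is diffeomorphic to $\HP^2$ \cite{KS}.
\end{enumerate}
The numerical restrictions in the next proof are standard; compare
\cite{MG}.

\begin{proposition}\label{class}
Let $M$ be a closed three-connected almost complex eight-manifold. Then
$\chi(M)=6d$ and $b_4(M)=6d-2$ for some integer $d\geq1$. If $d\leq2$, then
$M$ is diffeomorphic to $M_d$.
\end{proposition}

\begin{proof}
Orient $M$ by the almost complex structure, and let $\sigma$ be its
signature. Since $c_1=c_3=0$, we have $p_1=-2c_2$ and $p_2=c_2^2+2c_4$. The
signature theorem and the formula for the Todd genus read
\begin{align*}
 45\sigma=3c_2^2+14\chi,\qquad 720\Td=3c_2^2-\chi .
\end{align*}
Hence $\chi=3\sigma-48\Td$. The $\chi_y$-genus is a palindromic polynomial
of degree four with integer coefficients \cite{Hirzebruch}. Its values at
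$y=0,1,-1$ are $\Td$, $\sigma$ and $\chi$. So $\Td\in\ZZ$ and
$\chi\equiv\sigma\pmod4$, which forces $\sigma$ to be even. As $\chi\geq2$,
there is an integer $d\geq1$ with
\begin{align}\label{numbers}
 \chi=6d,\qquad b_4=6d-2,\qquad\sigma=2d+16\Td,\qquad c_2^2=2d+240\Td .
\end{align}

Suppose $d\leq2$. The inequality $|\sigma|\leq b_4$ gives $\Td=0$. The
intersection form then has signature $(4d-1,2d-1)$. It is odd because
$8\nmid\sigma$, and being indefinite it is diagonal. The class
$\kappa=p_1/2=-c_2$ reduces to the Wu class, so it is characteristic. It is
not divisible by two, since the form is odd, and $\kappa^2=2d\leq4$. Hence
$\kappa$ is primitive. The manifold $M_d$ has the same intersection form,
and its class $p_1/2$ is also primitive and characteristic of square $2d$.

For $d=2$ these two classes differ by an isometry, by (b). For $d=1$ write
the form as $x_1^2+x_2^2+x_3^2-x_0^2$. A characteristic vector of square
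two has odd coordinates, which we may take positive. If $x_0>1$, then
\begin{align*}
 x_0^2<(x_1+x_2+x_3)^2\leq3(x_0^2+2)<9x_0^2 .
\end{align*}
Reflection in the vector $(1,1,1,1)$, of square two, replaces $x_0$ by
$2x_0-x_1-x_2-x_3$, which is smaller in absolute value. Repeating this and
changing signs, we reach $x_0=1$, and then the vector is $(1,1,1,1)$. So
here too there is a single orbit.

By (a), $M$ is diffeomorphic to $M_d\#\Sigma$ for a homotopy sphere
$\Sigma$. By (c), the sphere is absorbed by a summand $\HP^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Part (ii) holds by construction. By Proposition~\ref{conn} and
\eqref{euler}, the fourfold $X_d$ is three-connected with Euler
characteristic $6d$, so Proposition~\ref{class} gives (i). The same
proposition gives the last assertion, since $6d-2\leq15$ implies $d\leq2$.
\end{proof}

\begin{remark}\label{limit}
Suppose that a fourfold \eqref{global} is three-connected. The Leray
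spectral sequence gives $\dim H^0(\cH^1)=1$ and $H^1(\cH^1)=0$. By
\eqref{count} we get $\sum r_j\leq11$, so there are at most three fibers of
type three. Any construction of $M_d$ with $d\geq4$ as a torus fibration
over $\PP^1$ must therefore use other singular fibers.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AM}
Michael Albanese and Aleksandar Milivojevi\'c, \emph{On the minimal sum of
Betti numbers of an almost complex manifold}, Differential Geom. Appl.
\textbf{62} (2019), 101--108.

\bibitem{Blanchard}
Andr\'e Blanchard, \emph{Recherche de structures analytiques complexes sur
certaines vari\'et\'es}, C. R. Acad. Sci. Paris \textbf{236} (1953),
657--659.

\bibitem{AC}
Claude and Levent Alp\"oge, \emph{The $(3,4,\infty)$ modular family of
$2$-tori, completed at its three special points, is a complex structure on
$S^6$}, Preprint, \url{https://alpo.ge/s6.pdf}, 2026.

\bibitem{Donaldson}
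Simon K. Donaldson, \emph{The approximation of instantons}, Geom. Funct.
Anal. \textbf{3} (1993), 179--200.

\bibitem{Engel}
Philip Engel, \emph{Complex structures on $S^6$}, arXiv:2609.38442, 2026.

\bibitem{GTY}
Min Gao, Zizhou Tang, and Wenjiao Yan, \emph{A complex structure on
$T^2\times S^4$: the genus-one case of Calabi's problem},
arXiv:2610.06067, 2026.

\bibitem{Gournay}
Antoine Gournay, \emph{A Runge approximation theorem for
pseudo-holomorphic maps}, Geom. Funct. Anal. \textbf{22} (2012), 311--351.

\bibitem{Hirzebruch}
Friedrich Hirzebruch, \emph{Topological methods in algebraic geometry},
third ed., Springer, 1966.

\bibitem{KS}
Linus Kramer and Stephan Stolz, \emph{A diffeomorphism classification of
manifolds which are like projective planes}, J. Differential Geom.
\textbf{77} (2007), 177--188.

\bibitem{Matsumoto}
Yukio Matsumoto, \emph{On $4$-manifolds fibered by tori}, Proc. Japan
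Acad. Ser. A \textbf{58} (1982), 298--301.

\bibitem{MG}
Stefan M\"uller and Hansj\"org Geiges, \emph{Almost complex structures on
$8$-manifolds}, Enseign. Math. (2) \textbf{46} (2000), 95--107.

\bibitem{Mumford}
David Mumford, \emph{An analytic construction of degenerating abelian
varieties over complete rings}, Compositio Math. \textbf{24} (1972),
239--272.

\bibitem{Su}
Zhixu Su, \emph{Almost complex manifold with Betti number $b_i=0$ except
$i=0,n/2,n$}, Preprint, 2022.

\bibitem{Via}
Jeff Viaclovsky, \emph{A two-parameter family of complex structures on
$S^6$}, arXiv:2609.33785, 2026.

\bibitem{Combs}
Jeff Viaclovsky, \emph{Combs and complex structures on the six-sphere},
arXiv:2610.10451, 2026.

\bibitem{Wall}
C. T. C. Wall, \emph{Classification of $(n-1)$-connected $2n$-manifolds},
Ann. of Math. (2) \textbf{75} (1962), 163--189.

\bibitem{WallO}
C. T. C. Wall, \emph{On the orthogonal groups of unimodular quadratic
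forms}, Math. Ann. \textbf{147} (1962), 328--338.

\bibitem{Yang}
Xiufan Yang, \emph{Compact complex threefolds fibred by two-dimensional
complex tori}, arXiv:2609.29666, 2026.

\bibitem{Yau}
Shing-Tung Yau, \emph{Open problems in geometry}, Proc. Sympos. Pure Math.,
vol.~54, Part~1, Amer. Math. Soc., 1993, pp.~1--28.

\end{thebibliography}
\end{document}
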